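\documentclass{amsart}

\usepackage{amsmath, amssymb, hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\newcommand{\ls}{\leqslant}
\newcommand{\gr}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Small ball estimates and equilateral sets in normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every $n$-dimensional real normed space contains $n^{1/2-o(1)}$ points at equal mutual distances. Petty conjectured that $n+1$ such points always exist, and the general bound of Swanepoel and Villa is $\exp(c\sqrt{\log n})$. More generally, for $\delta\gr n^{-1/2}$, every metric space on $n^{-o(1)}/\delta$ points with distances in $[1,1+\delta]$ embeds isometrically into every $n$-dimensional normed space. The Euclidean space shows that this is optimal up to the factor $n^{o(1)}$. The proof derives a small ball estimate from the sharp Young inequality and converts it, by means of hypercontractivity, into the boundary conditions of a fixed point problem.
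\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Much of the local theory of normed spaces concerns structures that are present, up to a small error, in every space of high dimension. Considerably less is known when no error is allowed. The simplest instance is the regular simplex. A subset of a real normed space $X$ is called {\it equilateral} if all distances between its distinct points are equal, and $e(X)$ denotes the largest cardinality of such a set. Equivalently, $e(X)$ is the largest number of pairwise touching translates of the unit ball. Petty \cite{Pet} proved in 1971 that $e(X)\ls 2^n$ when $\dim X=n$, and conjectured that
\begin{equation}\label{eq:petty}
e(X)\gr n+1 .
\end{equation}
This is known for $n\ls 3$ \cite{Pet}, for $n=4$ by the work of Makeev \cite{Mak}, and for $n=5$ by a recent result of Yang \cite{Yang}.

In high dimensions, Brass \cite{Bra} and Dekster \cite{Dek} used Brouwer's theorem to verify \eqref{eq:petty} for spaces very close to $\ell_2^n$. By Dvoretzky's theorem this gives $e(X)\gr c(\log n/\log\log n)^{1/3}$ in general.\footnote{The letters $c,C$ stand for positive absolute constants, and a subscript indicates dependence on a parameter. Logarithms are natural and $[M]=\{1,\ldots,M\}$.} Swanepoel and Villa \cite{SV} proved \eqref{eq:petty} for spaces close to $\ell_\infty^n$ and, invoking the dichotomy of Alon and Milman \cite{AM}, obtained
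\begin{equation}\label{eq:SV}
e(X)\gr \exp\big(c\sqrt{\log n}\big).
\end{equation}
This is the best general bound that we know of in the literature. Our first result replaces it by a power of the dimension.

\begin{theorem}[Equilateral sets]\label{thm:main-1}
For every $\eps>0$ there exists $n_0(\eps)$ such that every real normed space $X$ of dimension $n\gr n_0(\eps)$ satisfies
\[
e(X)\gr n^{1/2-\eps}.
\]
\end{theorem}

Theorem \ref{thm:main-1} does not reach the linear bound \eqref{eq:petty}, which remains open. On the other hand, we do determine the right exponent for the stable form of the question, in which the edge lengths of the simplex are prescribed arbitrarily in a short interval. This form was studied by Dekster and Wilker \cite{DW} in Euclidean space and by Dekster \cite{Dek} for general norms.

\begin{theorem}[Prescribed distances]\label{thm:main-2}
For every $\eps>0$ there exists $n_0(\eps)$ with the following property. Let $X$ be a real normed space of dimension $n\gr n_0(\eps)$ and let $n^{-1/2}\ls\delta\ls 1$. Then every metric space with at most $n^{-\eps}/\delta$ points, whose nonzero distances lie in $[1,1+\delta]$, embeds isometrically into $X$.
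\end{theorem}

Theorem \ref{thm:main-1} follows from the case $\delta=n^{-1/2}$, with $\eps/2$ in place of $\eps$. To see that Theorem \ref{thm:main-2} is optimal up to the factor $n^{\eps}$, take two groups of $s\gr2$ points, with distance $1+\delta$ within each group and distance $1$ between the groups. In a Euclidean realization the squared distance between the two barycenters equals $1-(1-1/s)(1+\delta)^2$. This forces $2s\ls 2+1/\delta$.

\medskip

The proof does not pass to a subspace with a special structure. Instead, we construct points $p_1(t),\ldots,p_m(t)$ which depend continuously on parameters $t_{il}\in[-1,1]$, one for each pair, so that
\begin{equation}\label{eq:faces}
\|p_i(t)-p_l(t)\|\ls 1 \ \text{ if } t_{il}=-1, \qquad \|p_i(t)-p_l(t)\|>1+\delta \ \text{ if } t_{il}=1 .
\end{equation}
The Poincar\'e--Miranda theorem then gives the exact distances. The points are barycenters of optimal transport maps, applied to a random sample. As in the work of Klartag and Moshe \cite{KM} on Dvoretzky's theorem, the underlying distribution is adapted to the norm through volume considerations, and no position has to be chosen. The first half of \eqref{eq:faces} holds by convexity. For a fixed $t$, the second half would follow from a small ball estimate.

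The difficulty is that the second half must hold on an entire face of a cube of dimension $\binom m2$, whereas the small ball estimate only allows a union bound over sets of much smaller dimension. We overcome this in two steps. First, we average the points over a small random tree of perturbations. Using hypercontractivity, we show that the lower bound for the average is certified by a linear functional whose margin is large {\it relative to its own fluctuation}. Second, we keep only a sparse random set of the points, and we use the parameters attached to the discarded points to keep all these fluctuations small. A shattering lemma shows that this can be done for every value of the remaining parameters.

The small ball estimate is proved in Section 2. Section 3, which does not involve the norm, produces the functionals with a relative margin. The two are combined in Section 4 to prove Theorem \ref{thm:main-2}.

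\section{A small ball estimate}

Throughout the paper $X=(\R^n,\|\cdot\|)$ has unit ball $K$, the dual unit ball is $K^\circ$, and the volume $|\cdot|$ is normalized by $|K|=1$. We fix $\eps\in(0,1/10)$ and assume that $n$ is sufficiently large in terms of $\eps$. It suffices to prove Theorem \ref{thm:main-2} for metric spaces with at most $n^{-4\eps}/\delta$ points, so we may assume that
\[
n^{-1/2}\ls \delta\ls n^{-4\eps}, \qquad\text{and we set}\qquad M:=\lfloor n^{-2\eps}/\delta\rfloor\ls\sqrt n .
\]
The goal of this section is the following construction.

\begin{proposition}\label{prop:cloud}
There exist random points $z_i(\Gamma)\in 2K$, indexed by $i\in[M]$ and $\Gamma\subset[M]\setminus\{i\}$, with the following properties.
\begin{enumerate}
\item With probability at least $9/10$, we have $\|z_i(\Gamma)-z_l(\Gamma')\|\ls1$ whenever $l\in\Gamma$ and $i\in\Gamma'$.
\item Let $i\ne l$ and $Q\ls n^{\eps/2}$. Let $Z_1,\ldots,Z_Q$ be convex combinations, with non-random coefficients, of the vectors $z_i(\Gamma)-z_l(\Gamma')$ with $\Gamma,\Gamma'\subset[M]\setminus\{i,l\}$. Then, with probability at least $1-\exp(-n^{\eps/2})$, there exists $\phi\in K^\circ$ such that $\phi(Z_s)\gr 1+2\delta$ for all $s\ls Q$.
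\end{enumerate}
\end{proposition}

The relevant parameter is the largest volume over which a distribution can be spread while two independent samples from it retain a fair chance of being close. Namely, let $\omega$ be the supremum of $1/\|f\|_\infty$ over all bounded, compactly supported probability densities $f$ such that
\begin{equation}\label{eq:omega}
\iint_{\|x-y\|\ls1}f(x)f(y)\,dx\,dy\gr \exp(-n^\eps).
\end{equation}
The uniform density on $K/2$ shows that $\omega\gr2^{-n}$. Also $\omega<\infty$, since the integral is at most $\|f\|_\infty$. If $z,z'$ are independent random vectors in $2K$ with densities bounded by $e^{-4n\delta}/\omega$, then
\begin{equation}\label{eq:sb}
\Prob\{\|z-z'\|\ls 1+3\delta\}\ls 2\exp(-n^\eps).
\end{equation}
Indeed, the average of the densities of $z/(1+3\delta)$ and $z'/(1+3\delta)$ is bounded by $e^{-n\delta}/\omega$, and hence it violates \eqref{eq:omega}. We will use translation invariance to find sets which are large enough for \eqref{eq:sb} to apply, and which still contain many close pairs.

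\subsection{Entropy modulo translations}

We write $h$ for the differential entropy and $I$ for the mutual information. The sharp Young inequality of Beckner and of Brascamp and Lieb, with all three exponents equal to $3/2$, has the following entropic form (see \cite{CCE}): if $u,v$ are random vectors in $\R^n$ with a bounded, compactly supported joint density, then
\begin{equation}\label{eq:young}
h(u,v)\ls \tfrac23\big(h(u)+h(v)+h(u+v)\big)-\tfrac n2\log\tfrac43 .
\end{equation}
The {\it shape} of a family $(u_1,\ldots,u_r)$ of random vectors is $(u_2-u_1,\ldots,u_r-u_1)$. Reordering the family changes the shape by a volume preserving linear map, so the entropy of the shape does not depend on the order.

\begin{lemma}\label{lem:shape}
Let $(x_j,y_j)$, $j\ls 3k$, be exchangeable pairs of random vectors in $\R^n$ with a bounded, compactly supported joint density. Let $H_j$ be the entropy of the shape of $(x_1,y_1,\ldots,x_j,y_j)$. Then
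\[
2H_{2k}-H_k-H_{3k}\gr \tfrac n2\log\tfrac43 .
\]
\end{lemma}

\begin{proof}
Split the pairs into three consecutive blocks of length $k$, with shapes $s_1,s_2,s_3$. Put $s=(s_1,s_2,s_3)$, $u=x_1-x_{k+1}$ and $v=x_{k+1}-x_{2k+1}$. Then $H_k=h(s_2)$, $H_{2k}=h(s_1,s_2,u)=h(s_2,s_3,v)$ and $H_{3k}=h(s,u,v)$. By the chain rule,
\[
2H_{2k}-H_k-H_{3k}=I\big((s_1,u);(s_3,v)\,\big|\,s_2\big)\gr I(u;v\,|\,s)=h(u\,|\,s)+h(v\,|\,s)-h(u,v\,|\,s).
\]
Exchangeability of the blocks gives $h(u\,|\,s)=h(v\,|\,s)=h(u+v\,|\,s)$. It remains to apply \eqref{eq:young} conditionally on $s$.
\end{proof}

\subsection{Large sets with many close pairs}

For Borel sets $U,V$ of finite positive volume, let $p(U,V)$ be the proportion of pairs $(x,y)\in U\times V$ with $\|x-y\|\ls1$.

\begin{lemma}\label{lem:UV}
There exist Borel sets $U,V\subset 2K$ such that $|U|\,|V|\,p(U,V)^{M+1}\gr 40\,\omega^2e^{8n\delta}$.
\end{lemma}

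\begin{proof}
Let $k=\lfloor n^{-\eps}/\delta\rfloor$, and choose $f$ satisfying \eqref{eq:omega} with $\|f\|_\infty\ls2/\omega$. Take independent vectors $x_j,y_j$, $j\ls 3k$, with density $f$, and condition on the event that $\|x_j-y_{j'}\|\ls1$ for all $j,j'$. By two applications of Jensen's inequality, this event has probability at least $\exp(-9k^2n^\eps)\gr\exp(-9n^{1-\eps})$. Thus the conditioned law has relative entropy at most $9n^{1-\eps}$ with respect to the product law. With $H_j$ as in Lemma \ref{lem:shape}, the chain rule for relative entropy yields
\[
H_{3k}-H_{2k}\gr h\big((x_j,y_j)_{j>2k}\,\big|\,(x_j,y_j)_{j\ls 2k}\big)\gr 2k\log(\omega/2)-9n^{1-\eps}.
\]
Set $\Delta_j=H_{j+1}-H_j-2\log(\omega/2)$. If $s$ denotes the shape of the first $j$ pairs, then by exchangeability
\begin{equation}\label{eq:second}
\Delta_j-\Delta_{j+1}=I\big((x_{j+1}-x_1,\,y_{j+1}-x_1);(x_{j+2}-x_1,\,y_{j+2}-x_1)\,\big|\,s\big)\gr0 .
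\end{equation}
Therefore Lemma \ref{lem:shape} gives $\Delta_k\gr\frac1k\big(\frac n2\log\frac43-9n^{1-\eps}\big)\gr n/(10k)$. On the other hand, $H_2-H_1\ls h(x_2-y_1)+h(y_2-x_1)\ls0$, so that $\Delta_1\ls2n$. Hence there is $j<k$ with
\[
\Delta_j-\Delta_{j+1}\ls\Delta_j\log\frac{\Delta_j}{\Delta_{j+1}}\ls \Delta_j\,\frac{\log(20k)}{k-1}\ls\frac{\Delta_j}{2M}.
\]
Put $x=x_{j+1}-x_1$ and $y=y_{j+2}-x_1$. These vectors lie in $2K$ and satisfy $\|x-y\|\ls1$. Interchanging $y_{j+1}$ and $y_{j+2}$ preserves the joint law, so $h(x,y\,|\,s)=H_{j+1}-H_j$. By \eqref{eq:second} we have $I(x;y\,|\,s)\ls\Delta_j/(2M)$. Consequently, after conditioning on a suitable value of $s$,
\begin{equation}\label{eq:pair}
h(x,y)-M\,I(x;y)\gr 2\log(\omega/2)+\frac n{20k}.
\end{equation}

It remains to pass from entropies to sets. Let $f_1,f_2$ be the densities of $x,y$, and let $b=\lfloor-\log f_1(x)\rfloor$ and $b'=\lfloor-\log f_2(y)\rfloor$. Denote the corresponding level sets by $U_b,V_{b'}\subset2K$. Since $|U_b|\ls e^{b+1}$, we have $\E\log|U_b|\ls h(x)+1$, and likewise for $V_{b'}$. By \eqref{eq:pair}, $h(x)\gr h(x,y)-\log|2K|\gr-3n$. Together with $\E(-\log f_1(x))_+\ls\log|2K|+1$, this gives $\E|b|\ls Cn$, and the same holds for $b'$. So the discrete entropy of $(b,b')$ is at most $C\log n$, and
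\[
h(x,y)\ls C\log n+\E\log\big(|U_b|\,|V_{b'}|\,p(U_b,V_{b'})\big).
\]
Combining these estimates we obtain
\begin{align*}
\E\log\big(|U_b|\,|V_{b'}|\,p(U_b,V_{b'})^{M+1}\big)&\gr (M+1)\big(h(x,y)-C\log n\big)-M\big(h(x)+h(y)+2\big)\\
&\gr 2\log(\omega/2)+\frac n{20k}-C'M\log n .
\end{align*}
The lemma follows, because $n/k\gr n^{\eps}\cdot n\delta$ and $M\ls\sqrt n\ls n\delta$.
\end{proof}

\subsection{Barycenters of transport maps}

We use two standard facts. For any two compactly supported probability densities $f_1,f_2$ there is a convex function $\psi$ on $\R^n$ whose gradient, the Brenier map, pushes $f_1$ forward to $f_2$ \cite{Bre}; it can be chosen measurably in parameters \cite[Corollary 5.22]{Vil}. Moreover, any such gradient satisfies $f_1=f_2(\nabla\psi)\det \nabla^2\psi$ almost everywhere on $\{f_1>0\}$, where $\nabla^2\psi$ is the Alexandrov Hessian \cite[Theorem 4.4]{McC}.

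\begin{proof}[Proof of Proposition \ref{prop:cloud}]
Take $U,V$ from Lemma \ref{lem:UV} and write $p=p(U,V)$ and $\nu=p^M|V|/20$. We begin with a dependent random choice (see \cite{FS}). Let $(y,Y_1,\ldots,Y_M)$ be uniformly distributed on the set defined by $y\in V$ and $Y_k\in U\cap(y+K)$, $k\ls M$. By Jensen's inequality this set has volume at least $p^M|U|^M|V|$. Hence the event
\begin{equation}\label{eq:common}
\Big|V\cap\bigcap_{k\ls M}(Y_k+K)\Big|\gr\nu
\end{equation}
fails with probability at most $1/20$, and the event $|U\cap(y+K)|\gr p|U|/2$ fails with probability at most $2^{-M}$. So we can fix $y$ such that $U'=U\cap(y+K)$ satisfies
\[
|U'|\,\nu\gr p^{M+1}|U|\,|V|/40\gr\omega^2e^{8n\delta},
\]
and such that \eqref{eq:common} has probability at least $9/10$ when $Y_1,\ldots,Y_M$ are independent and uniform on $U'$.

For $\Gamma\subset[M]$ let $W_\Gamma=V\cap\bigcap_{k\in\Gamma}(Y_k+K)$ if this set has volume at least $\nu$, and let $W_\Gamma=V$ otherwise. Let $\nabla\psi_\Gamma$ be the Brenier map between the uniform measures on $U'$ and $W_\Gamma$. It depends only on $(Y_k)_{k\in\Gamma}$. Define
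\[
z_i(\Gamma)=\tfrac12\big(Y_i+\nabla\psi_\Gamma(Y_i)\big),\qquad i\notin\Gamma .
\]
If \eqref{eq:common} holds, $l\in\Gamma$ and $i\in\Gamma'$, then almost surely
\[
z_i(\Gamma)-z_l(\Gamma')=\tfrac12\big(\nabla\psi_\Gamma(Y_i)-Y_l\big)+\tfrac12\big(Y_i-\nabla\psi_{\Gamma'}(Y_l)\big)\in K .
\]
This proves (1).

For (2), condition on $(Y_k)_{k\ne i,l}$. A convex combination $Z$ of the stated form equals $z-z'$, where $z=\sum_\Gamma\lambda_\Gamma z_i(\Gamma)$ is a function of $Y_i$ alone and $z'$ is a similar function of $Y_l$ alone. We have $z=\nabla\psi(Y_i)$ for the strongly convex function $\psi=\frac14\|\cdot\|_2^2+\frac12\sum_\Gamma\lambda_\Gamma\psi_\Gamma$, so $z$ has a density. By the concavity of $\log\det$,
\[
\det\nabla^2\psi\gr\prod_\Gamma(\det\nabla^2\psi_\Gamma)^{\lambda_\Gamma/2}\gr(\nu/|U'|)^{1/2}\quad\text{a.e. on }U'.
\]
Thus the density of $z$ is at most $(|U'|\nu)^{-1/2}\ls e^{-4n\delta}/\omega$, and the same is true for $z'$. By \eqref{eq:sb}, $\Prob\{\|Z\|\ls1+3\delta\}\ls2\exp(-n^\eps)$.

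Apply this to $Z=\sum_s\mu_sZ_s$, where $\mu$ runs over a $\delta/4$-net of the simplex in the $\ell_1$-metric, of cardinality at most $n^Q$. Since $\|Z_s\|\ls4$, outside an event of probability $2n^Q\exp(-n^\eps)\ls\exp(-n^{\eps/2})$ the norm is at least $1+2\delta$ on the convex hull of $Z_1,\ldots,Z_Q$. The separation theorem provides $\phi$.
\end{proof}

\section{Hypercontractivity and separation with a relative margin}

\subsection{Local norms of multilinear polynomials}

Let $D$ be a finite set and let $f$ be a polynomial on $\R^D$ which is multilinear, that is, of degree at most one in each variable. From now on $\|f\|_\infty$ denotes its supremum norm on $[-1,1]^D$. For $g\in\R^D$ and $s>0$ put
\[
\|f\|_{g,s}^2=\E f(g+s\xi)^2=\sum_{T\subset D}s^{2|T|}\big(\partial_Tf(g)\big)^2,
\]
where $\xi$ is uniform on $\{-1,1\}^D$ and $\partial_T=\prod_{k\in T}\partial_k$. Note that $\|f\|_{g,1/2}\ls\|f\|_\infty$ for $g\in[-\frac12,\frac12]^D$. If a random vector $y$ has independent, centered coordinates bounded by $s$, then
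\begin{equation}\label{eq:hyper}
\big(\E|f(g+y)|^r\big)^{1/r}\ls\|f\|_{g,s\sqrt r},\qquad r\gr2 .
\end{equation}
For $y=s\xi$ this follows from Bonami's hypercontractive inequality \cite{Bon}; see also \cite[Chapter 9]{OD}. The general case reduces to that one, because $|f|^r$ is convex in each variable.

Fix $\eta\in(0,1)$, and set
\[
a=n^{-\eta},\qquad \|f\|_g=\|f\|_{g,a}.
\]
On a finite rooted tree we define weights $w_v$ and random labels $g_v\in\R^D$ as follows. The root has weight $1$ and label $0$. If $v$ has $q$ children, then each child $u$ has weight $w_u=aw_v/q$ and label $g_u=g_v+a\xi_u$, where the $\xi_u$ are independent and uniform on $\{-1,1\}^D$. For large $n$ the total weight is at most $2$.

\begin{proposition}\label{prop:margin}
For $n\gr n_0(\eta)$ there exist an integer $Q\ls(\log n)^{C_\eta}$ and a rooted tree of height $L=\lceil2/\eta\rceil$, with at most $Q$ vertices, for which the following holds. Let $D$ be any finite set. Let $\F$ be a random compact convex set of multilinear polynomials on $\R^D$ with $\|f\|_\infty\ls6$, independent of the labels. Assume that for any $Q$ fixed points of $[-1,1]^D$, with probability at least $1-e^{-Q}$, some $f\in\F$ is at least $1/n$ at all of them. Then, with probability at least $1-\exp(-\log^2n)$, some $f\in\F$ satisfies
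\begin{equation}\label{eq:margin}
\sum_vw_v\big(f(g_v)-a^2\|f\|_{g_v}\big)\gr\frac1{2n}.
\end{equation}
\end{proposition}

The hypothesis directly gives a polynomial which is positive at all the labels, but it may be barely positive there and have large local norms. To improve it we use a minimal norm iteration, of the kind familiar from the construction of core-sets \cite{BC}, and we leave out one child at a time. The value at the omitted child is then a fresh random variable, which is likely enough to be comparable to the local norm.

\subsection{Proof of Proposition \ref{prop:margin}}

Let $d=\lceil11/\eta\rceil$, $N_0=\lceil\log^2n\rceil$, $N_{i+1}=N_i^{4d+8}$ and $Q=N_L$. Every vertex at level $i<L$ has $N_i^3$ children. For large $n$ the tree has at most $Q$ vertices, and all the labels below lie in $[-\frac12,\frac12]^D$. For a vertex $v$ at level $i$ define recursively
\[
\Psi_v(f)=-a^2\|f\|_{g_v}+\frac a{N_i^3}\sum_{u\text{ child of }v}\big(f(g_u)+\Psi_u(f)\big),
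\]
the sum being empty at the leaves. Each $\Psi_v$ is concave and continuous, and $|\Psi_v|\ls1$ on $\F$. Let $E_i=(3a)^{L-i}$, so that $E_i\gr n^{-3}$ and $E_0\ls1/(2n)$. We prove the following by downward induction on $i$.

\smallskip

\noindent {\it Claim $(i)$.} Fix $N_i$ labels $g_v\in[-ia,ia]^D$. Regard them as the labels of vertices at level $i$, and grow independently labeled subtrees from them. Then, with probability at least $1-e^{-N_i}$, some $f\in\F$ satisfies $f(g_v)\gr1/n$ and $\Psi_v(f)\gr-E_i$ for all these $v$.

\smallskip

Claim $(L)$ is the hypothesis. Claim $(0)$ implies the proposition, since the left-hand side of \eqref{eq:margin} is $f(g_v)+\Psi_v(f)$ for the root $v$. Assume Claim $(i+1)$, and write $N=N_i$, $q=N^3$ and $E=E_{i+1}$. We refer to the $N$ given vertices as roots and to the collection of their labeled subtrees as a forest.

\smallskip

\noindent {\it Step 1: reduction to one inequality.} Let $\F_0$ consist of those $f\in\F$ with $f(g_v)\gr1/n$ for all roots $v$. For a probability vector $\lambda$ on the roots, call the forest {\it $\lambda$-bad} if
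\begin{equation}\label{eq:bad}
\sum_v\lambda_v\Psi_v(f)<-2aE\qquad\text{for all }f\in\F_0 .
\end{equation}
Since $E_i=3aE$, the minimax theorem shows that if the conclusion of Claim $(i)$ fails, then the forest is $\lambda$-bad for some $\lambda$ in a fixed $aE$-net of the simplex in the $\ell_1$-metric. Such a net can be taken of size at most $n^{5N}$. It therefore suffices to fix $\lambda$ and to prove that $\E\beta\ls e^{-N^2}$, where $\beta$ is the conditional probability, given $\F$, that the forest is $\lambda$-bad.

\smallskip

\noindent {\it Step 2: estimates for a fresh child.} Splitting the sum which defines the local norm at degree $d$, we see that for $\|f\|_\infty\ls12$, $g\in[-\frac12,\frac12]^D$ and $1\ls b\ls Q$,
\begin{equation}\label{eq:trunc}
\|f\|_{g,ab}\ls b^d\|f\|_g+12(2ab)^d\ls b^d\|f\|_g+n^{-10}.
\end{equation}
Fix such an $f$, a root $v$ and a child $u$ of $v$. Let $u'$ be any vertex of the subtree of $u$. By \eqref{eq:hyper} and Jensen's inequality, both $f(g_{u'})$ and $\|f\|_{g_{u'}}$ have $L^q$-norm at most $\|f\|_{g_v,ab}$, where $b=(L+1)\sqrt q$. Moreover, $\Psi_u(f)$ is a linear combination of these variables with coefficients of total absolute value at most $2a$. Put $R=N^{2d}$. By \eqref{eq:trunc} and Markov's inequality, each of the bounds
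\begin{equation}\label{eq:dev}
|f(g_u)|\ls R\|f\|_{g_v}+n^{-9},\qquad |\Psi_u(f)|\ls aR\|f\|_{g_v}+n^{-9}
\end{equation}
fails with probability at most $e^{-q}$.

Suppose in addition that $f(g_v)\gr0$ and $\|f\|_{g_v}\gr n^{-4}$. Then $f(g_u)$ has nonnegative mean and $L^2$-norm $\|f\|_{g_v}$. By \eqref{eq:hyper} and \eqref{eq:trunc}, its $L^4$-norm is at most $2^{d+1}\|f\|_{g_v}$. H\"older's inequality gives $\E f(g_u)_+\gr\frac12\E|f(g_u)|\gr 2^{-2d-3}\|f\|_{g_v}$, and the Paley--Zygmund inequality yields
\begin{equation}\label{eq:anti}
\Prob\big\{f(g_u)\gr c_\eta\|f\|_{g_v}\big\}\gr c_\eta .
\end{equation}

\smallskip

\noindent {\it Step 3: bad forests increase the minimal norm.} Consider the Euclidean norm $\|f\|_\lambda=(\sum_v\lambda_v^2\|f\|_{g_v}^2)^{1/2}$, the sum being over the roots. Draw $\ell=N^{4d+3}$ independent forests on the same roots. Let $\F_t$ be the compact convex set of those $f\in\F_0$ which satisfy
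\begin{equation}\label{eq:constraint}
f(g_u)+\Psi_u(f)\gr-E
\end{equation}
for every child $u$ of a root in the first $t$ forests. Let $f_t$ be the element of $\F_t$ of minimal norm and put $m_t=\|f_t\|_\lambda$, with $m_t=\infty$ if $\F_t$ is empty. There are $N(\ell q+1)\ls N_{i+1}$ roots and children of roots in total. Condition on their labels and apply Claim $(i+1)$ to them, with auxiliary subtrees at the roots. This gives
\begin{equation}\label{eq:empty}
\Prob\{m_\ell=\infty\}\ls e^{-N_{i+1}}.
\end{equation}

Now fix $\F$, and set $\theta=1/(RN)$ and $\beta_0=e^{-c_\eta q}+2qe^{-q}$. We show by induction on $t$ that
\begin{equation}\label{eq:growth}
\Prob\big\{m_t^2\gr(1+\theta^2)^{t-1}E^2\,\big|\,\F\big\}\gr(\beta-\beta_0)_+^t .
\end{equation}
If the first forest is $\lambda$-bad and $m_1<\infty$, then $-2aE>\sum_v\lambda_v\Psi_v(f_1)\gr-a^2\sqrt N\,m_1-aE$, whence $m_1\gr E$. This is the case $t=1$.

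For the inductive step, fix the first $t$ forests and assume that $E\ls m_t<\infty$. Choose a root $v$ with $\lambda_v\|f_t\|_{g_v}\gr m_t/\sqrt N$; this quantity is at least $n^{-4}$. For each child $u$ of $v$ in forest $t+1$, define $f^u$ in the same way as $f_{t+1}$, but omitting the constraint \eqref{eq:constraint} for $u$. (If the remaining constraints cannot be met, put $f^u=f_t$.) Then $f^u$ is independent of $g_u$ and of all the labels in the subtree of $u$. By \eqref{eq:anti} for $f_t$, and by \eqref{eq:dev} for $f^u-f_t$ and for $f^u$, outside an event of probability $\beta_0$ there is a child $u$ of $v$ for which
\begin{equation}\label{eq:goodchild}
\lambda_v\big(f^u(g_u)+\Psi_u(f^u)\big)\gr\frac{c_\eta m_t}{\sqrt N}-R\|f^u-f_t\|_\lambda-aR\|f^u\|_\lambda-2n^{-9}.
\end{equation}
Suppose that this happens and that $m_{t+1}^2<(1+\theta^2)m_t^2$. We have $f^u\in\F_t$ and $\|f^u\|_\lambda\ls m_{t+1}\ls 2m_t$. The minimality of $f_t$ in the convex set $\F_t$ implies that
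\[
\|f^u-f_t\|_\lambda^2\ls\|f^u\|_\lambda^2-m_t^2\ls\theta^2m_t^2 .
\]
So the right-hand side of \eqref{eq:goodchild} is at least $c_\eta m_t/(2\sqrt N)$. Since $f^u$ satisfies \eqref{eq:constraint} for all the other children in forest $t+1$, for this forest we get
\[
\sum_{v'}\lambda_{v'}\Psi_{v'}(f^u)\gr-2a^2\sqrt N\,m_t-aE+\frac aq\cdot\frac{c_\eta m_t}{2\sqrt N}\gr-aE .
\]
Here we used that $N$, $q$ and $R$ are bounded by powers of $\log n$, while $a=n^{-\eta}$. Thus forest $t+1$ is not $\lambda$-bad. We conclude that $m_{t+1}^2\gr(1+\theta^2)m_t^2$ with conditional probability at least $\beta-\beta_0$. This is trivially true also when $m_t=\infty$, and \eqref{eq:growth} follows.

Finally, $(1+\theta^2)^{\ell-1}E^2\gr e^{N/2}n^{-6}>36$, whereas a finite $m_\ell$ is at most $6$. Hence \eqref{eq:empty} and \eqref{eq:growth} give $\E(\beta-\beta_0)_+^\ell\ls e^{-N_{i+1}}$. By Jensen's inequality, $\E\beta\ls\beta_0+e^{-N^5}\ls e^{-N^2}$, as required in Step 1. \qed

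\section{Prescribing the distances}

We now specify the parameters
\[
\alpha=n^{-\eps},\qquad j=\lceil8/\eps\rceil,\qquad \eta=\frac{\eps}{20\,j^2\,9^j},\qquad a=n^{-\eta},\qquad\gamma=a^{2j+3}.
\]
Three auxiliary lemmas precede the proof of Theorem \ref{thm:main-2}.

\subsection{Patterns}

A {\it pattern} on $J\subset D$ is an element $\rho\in\{-1,0,1\}^J$. It acts on $x\in\R^D$ by
\[
(\rho*x)_k=\begin{cases}\rho_k,& k\in J,\ \rho_k\ne0,\\ x_k,& k\in J,\ \rho_k=0,\\ x_k/3,& k\notin J.\end{cases}
\]
Thus a coordinate outside $J$ receives the average of its three possible values. For a multilinear $f$ and a probability measure $\pi$ on the patterns on $J$, write $f_\rho(x)=f(\rho*x)$ and $f_\pi=\sum_\rho\pi(\rho)f_\rho$. We say that $\pi$ is {\it one-signed} if no coordinate takes both values $1$ and $-1$ with positive probability. For such measures there is little cancellation in $f_\pi$.

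\begin{lemma}\label{lem:cancel}
If $\pi$ is one-signed and $g\in[-1,1]^D$, then $\sum_\rho\pi(\rho)\|f_\rho\|_g\ls(8/a)^{|J|}\|f_\pi\|_g$.
\end{lemma}

\begin{proof}
Choose signs $\tau_k$ such that $\rho_k\in\{0,\tau_k\}$ almost surely. For the zero pattern we can write $f_0=\sum_{T\subset J}F_T$, where $F_T$ is the product of $\prod_{k\in T}(x_k-\tau_k)$ and a polynomial in the variables outside $J$. Then $f_\rho$ is the sum of the $F_T$ over those $T$ on which $\rho$ vanishes. With $\pi_T=\pi\{\rho|_T=0\}$, we get
\[
f_\pi=\sum_{T\subset J}\pi_TF_T,\qquad \sum_\rho\pi(\rho)\|f_\rho\|_g\ls\sum_{T\subset J}\|\pi_TF_T\|_g .
\]
Let $P_k$ be the operator which substitutes $\tau_k$ for $x_k$. If $F=F'+(x_k-g_k)F''$, where $F',F''$ do not involve $x_k$, then $\|F\|_g^2=\|F'\|_g^2+a^2\|F''\|_g^2$. Hence $P_k$ and $\mathrm{Id}-P_k$ have norm at most $4/a$. It remains to note that $\pi_TF_T=\prod_{k\in T}(\mathrm{Id}-P_k)\prod_{k\in J\setminus T}P_k\,f_\pi$.
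\end{proof}

The next statement is a variant of Pajor's form of the Sauer--Shelah lemma \cite{Paj}, and it is proved in the same way. Given $\tau\in\{-1,0,1\}^A$, call a family $\G\subset\{-1,0,1\}^A$ {\it $\tau$-full} if every pattern on $\{k:\tau_k=0\}$ extends to some $\sigma\in\G$ which satisfies $\sigma_k\in\{0,\tau_k\}$ whenever $\tau_k\ne0$.

\begin{lemma}\label{lem:shatter}
Every family $\G$ is $\tau$-full for at least $|\G|$ values of $\tau$.
\end{lemma}

\begin{proof}
We use induction on $|A|$, the empty case being trivial. Fix $k\in A$. Let $\G_0$ consist of the patterns on $A\setminus\{k\}$ all three of whose extensions lie in $\G$. For $s=\pm1$, let $\G_s$ consist of those whose extension by $0$ or by $s$ lies in $\G$. A pattern with $r$ extensions in $\G$ belongs to at least $r$ of these three families, so $\sum_s|\G_s|\gr|\G|$. If $\G_s$ is $\tau'$-full, then $\G$ is $(\tau',s)$-full.
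\end{proof}

\subsection{Sparse random sets of variables}

Apart from a few influential variables, a sparse random set of variables has little effect on a polynomial. The idea of setting the influential variables aside comes from regularity lemmas for low degree polynomials, such as the one in \cite{DSTW}.

\begin{lemma}\label{lem:sparse}
Let $f$ be multilinear on $\R^D$ with $\|f\|_\infty\ls6$, and let $g\in[-\frac12,\frac12]^D$. There exists $B\subset D$, with $|B|\ls j^2\alpha^{-1/2}$, having the following property. Let $A\subset D$ contain each element independently with probability $\alpha$. Then, with probability at least $1-n^{-j}$, the set $A$ is such that
\[
\Prob_y\big\{|f(g+y)-f(g)|>\gamma\|f\|_g+n^{-2}\big\}\ls n^{-3}
\]
for every random vector $y$, supported on $A\setminus B$, with independent centered coordinates bounded by $4$.
\end{lemma}

\begin{proof}
Put $c_T=\partial_Tf(g)$, $d=j^2$, $r=3\log n$ and $\Sigma_0=\sum_{1\ls|T|\ls d}c_T^2\ls a^{-2d}\|f\|_g^2$. Let $B$ be the set of those $k$ for which the terms with $T\ni k$ contribute more than $\sqrt\alpha\,\Sigma_0$ to this sum. Then $|B|\ls d\alpha^{-1/2}$.

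Let $\Sigma$ be the part of $\Sigma_0$ which corresponds to the sets $T\subset A\setminus B$. Expand $\E\Sigma^d$ and sum over the $d$ sets one at a time. At each stage, the sets which meet an earlier one contribute at most $d^2\sqrt\alpha\,\Sigma_0$, and the others contribute at most $\alpha\Sigma_0$. Hence $\E\Sigma^d\ls(2d^2\sqrt\alpha\,\Sigma_0)^d$. Since $\eps d\gr8j$, we get $\Sigma\ls\alpha^{1/4}\Sigma_0$ outside an event of probability $C_\eps n^{-2j}$. For the higher degrees, the bound $\|f\|_{g,1/2}\ls6$ gives
\[
\E\sum_{T\subset A,\ |T|>d}(16r)^{|T|}c_T^2\ls36(64r\alpha)^d\ls n^{-7j},
\]
so this sum is at most $n^{-5}$ outside an event of probability $n^{-2j}$. When both estimates hold, \eqref{eq:hyper}, applied to $f-f(g)$ as a polynomial in the variables of $A\setminus B$, yields
\[
\big(\E_y|f(g+y)-f(g)|^r\big)^{1/r}\ls(16r)^{d/2}\alpha^{1/8}a^{-d}\|f\|_g+n^{-5/2}\ls e^{-1}\big(\gamma\|f\|_g+n^{-2}\big),
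\]
by the choice of $\eta$. We conclude by Markov's inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main-2}}

Take the random points of Proposition \ref{prop:cloud}. For $x\in[-1,1]^{[M]\setminus\{i\}}$, let $z_i(x)$ be the average of $z_i(\Gamma)$ when $\Gamma$ contains each $k$ independently with probability $(1-x_k)/2$. This is a multilinear function of $x$. For a pair $e=\{i,l\}\subset[M]$ with $i<l$, let $D_e=e\times([M]\setminus e)$. For $x=(x^i,x^l)\in[-1,1]^{D_e}$ put
\[
Z_e(x)=z_i(x^i,1)-z_l(x^l,1),
\]
where the value $1$ is placed in coordinate $l$ of $z_i$ and in coordinate $i$ of $z_l$. Thus $Z_e(x)$ is a convex combination of the kind appearing in Proposition \ref{prop:cloud}(2). Independently of the points, label the tree of Proposition \ref{prop:margin} by vectors $g_v\in\R^{[M]\times[M]}$. We write $g_v^i$ for the $i$-th row with its diagonal entry removed, and we keep the notation $g_v$ for the restriction to $D_e$.

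\smallskip

\noindent {\it Step 1: choosing the functionals.} For each pair $e$ and each $J\subset[M]\setminus e$ with $|J|<j$, classify the one-signed measures $\pi$ on the patterns on $e\times J$ according to the integer parts of the numbers $\log(\pi(\rho)+n^{-2})/\log(1+\gamma)$. Let $\mathcal N_{e,J}$ contain one measure from each class. For every one-signed $\pi'$ there is then $\pi\in\mathcal N_{e,J}$ with
\begin{equation}\label{eq:net}
|\pi'(\rho)-\pi(\rho)|\ls\gamma\pi(\rho)+n^{-2}\qquad\text{for all }\rho .
\end{equation}
We have $|\mathcal N_{e,J}|\ls(C\gamma^{-1}\log n)^{9^j}$. By the choice of $\eta$, for given $e$ and $J$ there are at most $n^{\eps/5}$ triples $(\pi,\rho,v)$, where $\pi\in\mathcal N_{e,J}$, $\rho$ is a pattern on $e\times J$ and $v$ is a vertex of the tree.

For $\phi\in K^\circ$ consider $f=\phi\circ Z_e-1-\delta$, which satisfies $\|f\|_\infty\ls6$. For fixed $(e,J,\pi)$, the polynomials $f_\pi$ form a random compact convex set as $\phi$ ranges over $K^\circ$. By Proposition \ref{prop:cloud}(2), this set satisfies the hypothesis of Proposition \ref{prop:margin}. There are at most $n^j$ choices of $(e,J,\pi)$. We can therefore fix the points and the labels so that Proposition \ref{prop:cloud}(1) holds and, for every $(e,J,\pi)$, there is $\phi\in K^\circ$ for which the corresponding $f=f^{e,J,\pi}$ satisfies
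\begin{equation}\label{eq:cert}
\sum_vw_v\big(f_\pi(g_v)-a^2\|f_\pi\|_{g_v}\big)\gr\frac1{2n}.
\end{equation}

\smallskip

\noindent {\it Step 2: choosing a sparse set of indices.} Fix $e$, $J$, a triple $(\pi,\rho,v)$ and $i\in e$, and let $f=f^{e,J,\pi}$. Regard $f_\rho$ as a polynomial in the variables $(i,k)$ with $k\notin e\cup J$, the remaining variables being frozen at $g_v$. Its local norm at $g_v$ is at most $\|f_\rho\|_{g_v}$. Apply Lemma \ref{lem:sparse} to it, identifying $(i,k)$ with $k$. Let $B_e(J)\subset[M]\setminus(e\cup J)$ be the union of the resulting sets $B$ over all $(\pi,\rho,v)$ and both $i\in e$. Then $|B_e(J)|\ls\alpha^{-3/4}$.

Let $A\subset[M]$ contain each element independently with probability $\alpha$. Suppose that, for some pair $e$, every $J\subset A\setminus e$ with $|J|<j$ satisfies $B_e(J)\cap A\ne\emptyset$. Then $A$ contains distinct elements $k_1,\ldots,k_j$ such that $k_s\in B_e(\{k_1,\ldots,k_{s-1}\})$ for all $s$. For a given $e$ this has probability at most $(\alpha^{-3/4}\alpha)^j\ls n^{-2}$, and there are at most $n$ pairs. Also, Lemma \ref{lem:sparse} has been applied at most $n^{j/2+2}$ times. Hence we can fix $A$, with $|A|\gr\alpha M/2$, for which all these applications succeed and every pair $e\subset A$ has a set
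\[
J_e\subset A\setminus e,\qquad |J_e|<j,\qquad B_e(J_e)\cap A=\emptyset .
\]

Let $i\in e\subset A$ and let $\sigma^i$ be a pattern on $A\setminus\{i\}$. Define $y=y_{e,v}(\sigma^i)\in\R^{D_e}$ by
\[
y_{(i,k)}=3(\sigma^i*g^i_v)_k-(g_v^i)_k,\qquad k\in A\setminus(e\cup J_e),
\]
all other coordinates being zero. If $\sigma^i$ is uniformly distributed, these coordinates are independent, centered and bounded by $4$. Let $\G_i$ be the family of those $\sigma^i$ for which
\begin{equation}\label{eq:typical}
\big|f_\rho\big(g_v+y_{e,v}(\sigma^i)\big)-f_\rho(g_v)\big|\ls\gamma\|f_\rho\|_{g_v}+n^{-2},\qquad f=f^{e,J_e,\pi},
\end{equation}
for all pairs $e\subset A$ containing $i$ and all triples $(\pi,\rho,v)$. By Lemma \ref{lem:sparse} and the union bound, $\G_i$ contains at least three quarters of all the patterns on $A\setminus\{i\}$.

\smallskip

\noindent {\it Step 3: the family of configurations.} For $\tau\in\{-1,0,1\}^A$, let $S$ be the set of those $i\in A$ for which $\tau_i=0$ and $\G_i$ is $\tau|_{A\setminus\{i\}}$-full. By Lemma \ref{lem:shatter}, the average of $|S|$ over $\tau$ is at least $|A|/4$. Fix $\tau$ with
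\[
|S|\gr\alpha M/8\gr n^{-4\eps}/\delta .
\]
For each $i\in S$ and each pattern on $S\setminus\{i\}$, fix an extension $\sigma^i\in\G_i$ with $\sigma^i_k\in\{0,\tau_k\}$ for all $k\in A\setminus S$.

Let $t=(t_{il})\in[-1,1]^{\binom S2}$. For $i\in S$, choose the coordinates $\sigma^i_l$, $l\in S\setminus\{i\}$, independently, equal to $\operatorname{sgn}t_{il}$ with probability $|t_{il}|$ and to $0$ otherwise. Let $\sigma^i\in\G_i$ be the fixed extension of this random pattern. With $w=\sum_vw_v$, define
\[
p_i(t)=\frac1w\sum_vw_v\,\E\,z_i(\sigma^i*g_v^i).
\]
These points depend continuously on $t$.

\smallskip

\noindent {\it Step 4: the boundary conditions.} We verify \eqref{eq:faces} for a pair $e=\{i,l\}\subset S$ with $i<l$. If $t_{il}=-1$, then $\sigma^i_l=\sigma^l_i=-1$. In this case $p_i(t)-p_l(t)$ is an average of vectors $z_i(\Gamma)-z_l(\Gamma')$ with $l\in\Gamma$ and $i\in\Gamma'$, so its norm is at most $1$.

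Let $t_{il}=1$, so that $\sigma^i_l=\sigma^l_i=1$. Let $\sigma$ be the random pattern on $e\times(A\setminus e)$ formed by $\sigma^i$ and $\sigma^l$, and let $\rho$ be its restriction to $e\times J_e$. By construction, the law $\pi'$ of $\rho$ is one-signed. Choose $\pi\in\mathcal N_{e,J_e}$ as in \eqref{eq:net}, and let $f=f^{e,J_e,\pi}$. Since $f=\phi\circ Z_e-1-\delta$ with $\phi\in K^\circ$, we have
\begin{equation}\label{eq:lower}
\|p_i(t)-p_l(t)\|-1-\delta\gr\frac1w\sum_vw_v\,\E f(\sigma*g_v).
\end{equation}
By the definition of the vectors $y_{e,v}$,
\[
f(\sigma*g_v)=f_\rho\big(g_v+y_{e,v}(\sigma^i)+y_{e,v}(\sigma^l)\big).
\]
Moreover, $f_\rho$ is the sum of a function of $x^i$ and a function of $x^l$. Hence \eqref{eq:typical}, applied to both $\sigma^i$ and $\sigma^l$, gives $f(\sigma*g_v)\gr f_\rho(g_v)-2\gamma\|f_\rho\|_{g_v}-2n^{-2}$. We take expectations and use \eqref{eq:net}, the bound $|f_\rho(g_v)|\ls\|f_\rho\|_{g_v}\ls6$ and Lemma \ref{lem:cancel} to obtain
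\begin{align*}
\E f(\sigma*g_v)&\gr f_\pi(g_v)-5\gamma\sum_\rho\pi(\rho)\|f_\rho\|_{g_v}-C_\eps n^{-2}\\
&\gr f_\pi(g_v)-5\gamma(8/a)^{2j}\|f_\pi\|_{g_v}-C_\eps n^{-2}\\
&\gr f_\pi(g_v)-a^2\|f_\pi\|_{g_v}-C_\eps n^{-2}.
\end{align*}
In view of \eqref{eq:cert} and $w\ls2$, the right-hand side of \eqref{eq:lower} is positive. This proves \eqref{eq:faces}.

Finally, let $r_{il}\in[1,1+\delta]$, $\{i,l\}\subset S$, be arbitrary. The continuous function $t\mapsto\|p_i(t)-p_l(t)\|-r_{il}$ is nonpositive on the face $t_{il}=-1$ and positive on the opposite face. By the Poincar\'e--Miranda theorem (see \cite{Kul}), these functions have a common zero. Since $|S|\gr n^{-4\eps}/\delta$, the proof is complete. \qed

\begin{thebibliography}{DSTW14}

\bibitem[AM83]{AM} N. Alon and V. D. Milman, Embedding of $\ell_\infty^k$ in finite dimensional Banach spaces, {\it Israel J. Math.} 45 (1983), 265--280.

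\bibitem[BC03]{BC} M. B\u{a}doiu and K. L. Clarkson, Smaller core-sets for balls, {\it Proc. 14th ACM-SIAM Symposium on Discrete Algorithms} (2003), 801--802.

\bibitem[Bon70]{Bon} A. Bonami, \'Etude des coefficients de Fourier des fonctions de $L^p(G)$, {\it Ann. Inst. Fourier} 20 (1970), 335--402.

\bibitem[Bra99]{Bra} P. Brass, On equilateral simplices in normed spaces, {\it Beitr\"age Algebra Geom.} 40 (1999), 303--307.

\bibitem[Bre91]{Bre} Y. Brenier, Polar factorization and monotone rearrangement of vector-valued functions, {\it Comm. Pure Appl. Math.} 44 (1991), 375--417.

\bibitem[CC09]{CCE} E. A. Carlen and D. Cordero-Erausquin, Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities, {\it Geom. Funct. Anal.} 19 (2009), 373--405.

\bibitem[Dek00]{Dek} B. V. Dekster, Simplexes with prescribed edge lengths in Minkowski and Banach spaces, {\it Acta Math. Hungar.} 86 (2000), 343--358.

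\bibitem[DW87]{DW} B. V. Dekster and J. B. Wilker, Edge lengths guaranteed to form a simplex, {\it Arch. Math.} 49 (1987), 351--366.

\bibitem[DSTW14]{DSTW} I. Diakonikolas, R. A. Servedio, L.-Y. Tan and A. Wan, A regularity lemma and low-weight approximators for low-degree polynomial threshold functions, {\it Theory Comput.} 10 (2014), 27--53.

\bibitem[FS11]{FS} J. Fox and B. Sudakov, Dependent random choice, {\it Random Structures Algorithms} 38 (2011), 68--99.

\bibitem[KM26]{KM} B. Klartag and S. Moshe, A polynomial bound in Dvoretzky's theorem, preprint (2026), arXiv:2610.03204.

\bibitem[Kul97]{Kul} W. Kulpa, The Poincar\'e--Miranda theorem, {\it Amer. Math. Monthly} 104 (1997), 545--550.

\bibitem[Mak07]{Mak} V. V. Makeev, Equilateral simplices in normed 4-space, {\it J. Math. Sci.} 140 (2007), 548--550.

\bibitem[McC97]{McC} R. J. McCann, A convexity principle for interacting gases, {\it Adv. Math.} 128 (1997), 153--179.

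\bibitem[O'D14]{OD} R. O'Donnell, {\it Analysis of Boolean Functions}, Cambridge University Press, 2014.

\bibitem[Paj85]{Paj} A. Pajor, {\it Sous-espaces $\ell_1^n$ des espaces de Banach}, Travaux en Cours 16, Hermann, Paris, 1985.

\bibitem[Pet71]{Pet} C. M. Petty, Equilateral sets in Minkowski spaces, {\it Proc. Amer. Math. Soc.} 29 (1971), 369--374.

\bibitem[SV08]{SV} K. J. Swanepoel and R. Villa, A lower bound for the equilateral number of normed spaces, {\it Proc. Amer. Math. Soc.} 136 (2008), 127--131.

\bibitem[Vil09]{Vil} C. Villani, {\it Optimal Transport: Old and New}, Springer, Berlin, 2009.

\bibitem[Yan26]{Yang} K. Yang, Petty's equilateral-set conjecture in dimension five, preprint (2026), arXiv:2610.39967.

\end{thebibliography}

\end{document}
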